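\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\br}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Miyaoka's inequality holds in characteristic $p$ up to $K^{2}/(p-1)$}
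\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a non-uniruled minimal model in characteristic $p$ the class $c_{2} + K^{2}/(p-1)$ has non-negative intersection with every product of nef divisors. The constant $1/(p-1)$ is optimal for every prime and in every dimension at least three. In particular, Miyaoka's semipositivity theorem for $c_{2}$ fails for non-uniruled varieties, and Raynaud's conjecture on surfaces with negative $c_{2}$ does not extend to higher dimensions. The proof uses towers of purely inseparable covers to bound the variance of the slopes of Frobenius pushforwards.
\end{abstract}

\maketitle

\section{Introduction}

Positivity of the canonical divisor places strong restrictions on the other Chern classes of a projective variety. The basic result of this kind is due to \cite{Miyaoka87}: if $X$ is a minimal model of dimension $n$ in characteristic $0$, then
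\begin{equation} \label{eq:miyaoka}
c_{2}(X) \cdot H_{1} \cdots H_{n-2} \geq 0
\end{equation}
for all nef divisors $H_{i}$. This inequality is a key input in the proofs of non-vanishing and abundance for threefolds. It rests on the generic semipositivity of the cotangent bundle of a non-uniruled variety.

In characteristic $p$ the inequality \eqref{eq:miyaoka} already fails for the surfaces of \cite{Raynaud78}. Raynaud conjectured that rational curves are always to blame, and \cite{SB91} proved this: a surface of general type with $c_{2}<0$ is uniruled. In higher dimensions it is then natural to ask whether \eqref{eq:miyaoka} holds for every minimal model that is not uniruled. Miyaoka's argument does not apply, since \cite{Ekedahl87} shows that the cotangent bundle of a non-uniruled variety need not be generically semipositive. Earlier work gives affirmative answers in some cases where $K_{X}$ is not big. \cite{Langer15} treats varieties with numerically trivial canonical class when $p$ is large compared to $n$, and \cite{XZ19} shows that for $p \geq 5$ a minimal threefold with $K_{X}^{3} = 0$ and $K_{X} \cdot c_{2}(X) < 0$ is uniruled.

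We show that the answer is negative in general, and we find the exact amount by which the inequality can fail.

\subsection{Main results}

We work over an algebraically closed field of characteristic $p>0$. Our varieties are allowed to be singular in codimension $3$, so that the results apply to minimal models with terminal singularities.

\begin{theorem} \label{theo:main}
Let $X$ be a normal projective variety of dimension $n \geq 2$ that is smooth in codimension $2$. Suppose that $X$ is not uniruled and that $K_{X}$ is $\QQ$-Cartier and nef. Then for all nef divisors $H_{1},\ldots,H_{n-2}$ we have
\begin{equation*}
\left( c_{2}(X) + \frac{1}{p-1} K_{X}^{2} \right) \cdot H_{1} \cdots H_{n-2} \geq 0.
\end{equation*}
\end{theorem}

For surfaces the correction term is unnecessary by \cite{SB91}. Our second main result shows that in every other dimension it cannot be improved.

\begin{theorem} \label{theo:examples}
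Fix a prime $p$ and an integer $n \geq 3$.
\begin{enumerate}
\item There is a smooth projective non-uniruled $n$-fold $X$ with $K_{X}$ ample, and an ample divisor $H$ on $X$, such that $c_{2}(X) \cdot H^{n-2} < 0$.
\item For every $c < \frac{1}{p-1}$ there is a terminal projective non-uniruled $n$-fold $X$ with $K_{X}$ nef and big, and an ample divisor $H$ on $X$, such that $(c_{2}(X) + cK_{X}^{2}) \cdot H^{n-2} < 0$. One can take $X$ to have isolated singularities, and to be smooth if $p \geq n$.
\end{enumerate}
\end{theorem}

When the correction term vanishes we recover Miyaoka's inequality itself. The following consequence of Theorem \ref{theo:main} extends the inequalities of \cite{Langer15} and \cite{XZ19} mentioned above to all dimensions and characteristics.

\begin{corollary} \label{coro:notbig}
Let $X$ be as in Theorem \ref{theo:main}. If $K_{X}$ has numerical dimension at most $1$, then \eqref{eq:miyaoka} holds. If $K_{X}$ is not big, then $c_{2}(X) \cdot K_{X}^{n-2} \geq 0$.
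\end{corollary}

\subsection{Purely inseparable covers}

Theorem \ref{theo:main} is a special case of an inequality which makes no assumption on $K_{X}$ or on rational curves. The role of these assumptions is taken over by the following invariant, which records how negative the canonical divisor of a purely inseparable cover can be.

\begin{definition} \label{defi:tau}
Let $X$ be a normal projective variety of dimension $n$ and let $\alpha$ be a product of $n-1$ ample classes. We define
\begin{equation*}
\tau(X,\alpha) = \sup_{\pi} \frac{-K_{Y} \cdot \pi^{*}\alpha}{\deg \pi},
\end{equation*}
where $\pi: Y \to X$ runs over the finite surjective purely inseparable morphisms from normal varieties.
\end{definition}

This number is finite and non-negative, and it vanishes when $X$ is not uniruled (see Lemma \ref{lemm:bendandbreak}).

\begin{theorem} \label{theo:general}
Let $X$ be a normal projective variety of dimension $n \geq 2$ that is smooth in codimension $2$. Let $D,H_{1},\ldots,H_{n-2}$ be ample $\QQ$-divisors and set $\alpha = D \cdot H_{1} \cdots H_{n-2}$ and $\tau = \tau(X,\alpha)$. Then
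\begin{equation*}
\big( (K_{X}^{2} - 2c_{2}(X)) \cdot H_{1} \cdots H_{n-2} \big) \, (D \cdot \alpha) \; \leq \; \frac{p+1}{p-1} (K_{X} \cdot \alpha + \tau)^{2} + \tau^{2}.
\end{equation*}
\end{theorem}

\subsection{Uniruled varieties}

For minimal models of general type which may be uniruled, lower bounds for $c_{2}$ in terms of $K_{X}^{2}$ were obtained for surfaces in \cite{GSZ23} and for threefolds in \cite[Theorem 5.1]{Zhang22}. Theorem \ref{theo:general} yields such a bound in every dimension, with a constant that is independent of $p$. Here we make no claim of optimality.

\begin{theorem} \label{theo:uniruled}
Let $X$ be a normal projective variety of dimension $n \geq 2$ that is smooth in codimension $2$. Suppose that $aK_{X}$ is Cartier for some integer $a>0$ and that one of $K_{X}$, $-K_{X}$ is nef and big. Then for all nef divisors $H_{1},\ldots,H_{n-2}$ we have
\begin{equation*}
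\big( c_{2}(X) + (2na+1)(4na+1) K_{X}^{2} \big) \cdot H_{1} \cdots H_{n-2} \geq 0.
\end{equation*}
\end{theorem}

\subsection{Summary of paper}

Miyaoka's method is to apply Bogomolov's inequality to the Harder--Narasimhan factors of $\Omega_{X}$. We apply it instead to the Frobenius pushforwards $F^{e}_{*}\OO_{X}$. In Section \ref{sect:variance} we show that $K_{X}^{2} - 2c_{2}(X)$ is bounded by the variance of the slopes of these sheaves, and that this variance can be estimated using any tower of purely inseparable covers of $X$. The covers may be singular in codimension $2$, but only their first Chern classes enter the estimate.

In Section \ref{sect:covers} we construct a suitable tower. Whenever the cotangent sheaf of a cover has slopes of both signs, we find a further cover whose canonical divisor has smaller degree. Bend-and-Break forces the process to stop. In Section \ref{sect:inequalities} we combine the two steps to prove Theorems \ref{theo:general}, \ref{theo:main} and \ref{theo:uniruled}.

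Section \ref{sect:examples} proves Theorem \ref{theo:examples} using inseparable quotients of Fermat hypersurfaces.

\section{Background} \label{sect:background}

An open subset of a normal variety is called big when it contains every point of codimension $1$. We write $F$ for the absolute Frobenius morphism.

Until Section \ref{sect:examples} we fix $X$, $D$, $H_{1},\ldots,H_{n-2}$ and $\alpha$ as in Theorem \ref{theo:general}. A codimension $2$ cycle class $\gamma$ on the smooth locus of $X$ extends uniquely to $X$, and we write
\begin{equation*}
\br{\gamma} = \gamma \cdot H_{1} \cdots H_{n-2}.
\end{equation*}
This gives a meaning to $\br{c_{2}(X)}$ and $\br{K_{X}^{2}}$. Up to a positive factor, $\br{\gamma}$ is the degree of $\gamma$ on a general complete intersection surface cut out by very ample multiples of the $H_{i}$. Such a surface is smooth and avoids the singular locus of $X$.

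\subsection{Covers and foliations}

By a \emph{cover} we mean the normalization $\pi: Y \to X$ of $X$ in a finite extension of $K(X)$ contained in $K(X)^{1/p^{\infty}}$. A morphism of covers $Y' \to Y$ has \emph{height $1$} if $K(Y')^{p} \subset K(Y)$. Every morphism of covers is a composition of morphisms of height $1$. We write $Y^{1/p^{e}}$ for the cover with function field $K(Y)^{1/p^{e}}$. It is isomorphic to $Y$ as a scheme, and this isomorphism identifies $Y^{1/p^{e}} \to Y$ with $F^{e}$.

By a \emph{bundle} on a cover $Y$ we mean a vector bundle on a big open subset of the smooth locus of $Y$. We shrink this subset whenever it is convenient. Thus a torsion-free sheaf defines a bundle and a saturated subsheaf defines a subbundle. We normalize degrees by setting
\begin{equation*}
\deg \EE = \frac{c_{1}(\EE) \cdot \pi^{*}\alpha}{\deg \pi}, \qquad \kappa(Y) = \deg \Omega_{Y}.
\end{equation*}
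With this convention degrees do not change under pullback to a further cover, and $\tau(X,\alpha)$ is the supremum of $-\kappa(Y)$.

A \emph{$p$-closed foliation} on $Y$ is a saturated subsheaf $\FF \subset T_{Y}$, possibly zero, which is stable under Lie brackets and $p$th powers. Its conormal bundle is $\NN = (T_{Y}/\FF)^{\vee}$. The \emph{cover associated to $\FF$} is the height $1$ morphism $g: Y' \to Y$ such that $K(Y')^{p}$ is the subfield of $K(Y)$ annihilated by $\FF$.

\begin{lemma}[\cite{Ekedahl87}] \label{lemm:ekedahl}
Let $Y$ be a cover and let $\FF \subset T_{Y}$ be a subbundle.
\begin{enumerate}
\item If there is no non-zero map to $T_{Y}/\FF$ from $\FF \otimes \FF$ or from $F^{*}\FF$, then $\FF$ is a $p$-closed foliation.
\item If $\FF$ is a $p$-closed foliation with conormal bundle $\NN$ and associated cover $g: Y' \to Y$, then $g^{*}\NN \cong F^{*}\Omega_{Y'/Y}$ and there is an exact sequence of bundles
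\begin{equation*}
0 \to g^{*}\NN \to g^{*}\Omega_{Y} \to \Omega_{Y'} \to \Omega_{Y'/Y} \to 0.
\end{equation*}
In particular $\kappa(Y') = \kappa(Y) - \frac{p-1}{p} \deg \NN$.
\end{enumerate}
\end{lemma}

These statements are \cite[Proposition 4.2 and Corollary 3.4]{Ekedahl87}, applied on big open subsets; see also \cite[Section 2.5]{JLR26}.

\subsection{Strong slopes}

The slope of a non-zero bundle is $\deg \EE / \rk \EE$. A bundle is \emph{strongly semistable} if all of its Frobenius pullbacks are slope semistable.

\begin{theorem}[\cite{Langer04}] \label{theo:langer}
Let $Y$ be a cover.
\begin{enumerate}
\item For any bundle $\EE$ on $Y$ and any $e \gg 0$, the Harder--Narasimhan factors of $F^{e*}\EE$ are strongly semistable.
\item A tensor product of strongly semistable bundles on $Y$ is strongly semistable.
\item A strongly semistable torsion-free sheaf $\GG$ on $X$ satisfies $\br{2\operatorname{ch}_{2}(\GG)} \leq \br{c_{1}(\GG)^{2}}/\rk \GG$.
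\end{enumerate}
\end{theorem}

\begin{proof}
For smooth projective varieties polarized by nef divisors, these are Theorems 2.7, 6.1 and 3.2 of \cite{Langer04}. In general we pull back to a smooth projective variety by a generically \'etale alteration \cite{deJong96}. Pullback by a separable generically finite morphism preserves and reflects semistability, since on a Galois closure the maximal destabilizing subsheaf is Galois invariant and so descends. This gives (1) and (2). For (3), passing to the double dual can only increase $\br{\operatorname{ch}_{2}}$, so we may assume that $\GG$ is reflexive. Then $\GG$ is locally free along a general complete intersection surface, and the inequality descends from the alteration by the projection formula.
\end{proof}

\begin{definition}
Let $\EE$ be a bundle of rank $r > 0$ and choose $e$ as in Theorem \ref{theo:langer}.(1). The \emph{strong slopes} $\lambda_{1} \geq \ldots \geq \lambda_{r}$ of $\EE$ are $p^{-e}$ times the slopes of the Harder--Narasimhan factors of $F^{e*}\EE$, each repeated according to the rank of the factor. Their sum is $\deg \EE$. We set
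\begin{equation*}
\| \EE \|^{2} = \sum_{i} \lambda_{i}^{2}, \qquad \Var(\EE) = \frac{1}{r} \sum_{i} \left( \lambda_{i} - \frac{\deg \EE}{r} \right)^{2}.
\end{equation*}
\end{definition}

We will use the following properties without further comment.
\begin{itemize}
\item Applying $F^{*}$ multiplies the strong slopes by $p$, and dualizing changes their signs.
\item Pullback by a morphism of covers $Y' \to Y$ does not change the strong slopes. Indeed, it preserves strong semistability because $Y^{1/p^{e}} \to Y$ factors through $Y'$ for large $e$.
\item Transporting a bundle along the isomorphism of schemes $Y^{1/p^{e}} \cong Y$ divides its strong slopes by $p^{e}$. This follows from the two previous properties.
\item The strong slopes of $\EE \otimes \EE'$ are the pairwise sums of those of $\EE$ and $\EE'$. Hence $\Var(\EE \otimes \EE') = \Var(\EE) + \Var(\EE')$.
\item The strong slopes of a subsheaf of $\EE$ are at most the largest strong slope of $\EE$. If every strong slope of $\EE$ exceeds every strong slope of $\EE'$, then every map $\EE \to \EE'$ is zero.
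\end{itemize}

\subsection{Bend-and-Break}

We recall the following form of the theorem of \cite{MM86} (see \cite[Theorem II.5.8]{Kollar96}). Let $Y$ be a projective variety of dimension $n$, let $M$ be a nef divisor, and let $C$ be an irreducible projective curve in the smooth locus of $Y$ with $K_{Y} \cdot C < 0$. Then every point of $C$ lies on a rational curve $R$ with $M \cdot R \leq 2n (M \cdot C)/(-K_{Y} \cdot C)$.

\begin{lemma} \label{lemm:bendandbreak}
For any nef and big Cartier divisor $M$ on $X$ we have $0 \leq \tau(X,\alpha) \leq 2n \, M \cdot \alpha$. If $X$ is not uniruled then $\tau(X,\alpha) = 0$.
\end{lemma}

\begin{proof}
Since $\kappa(X^{1/p^{e}}) = p^{-e}\kappa(X)$ we have $\tau(X,\alpha) \geq 0$. Suppose that $\pi: Y \to X$ is a cover with $\kappa(Y) < 0$. A general point of $Y$ lies on a complete intersection curve in the smooth locus whose class is proportional to $\pi^{*}\alpha$. We apply Bend-and-Break with the divisor $\pi^{*}M$ and take images in $X$. This shows that a general point of $X$ lies on a rational curve $R$ with
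\begin{equation*}
M \cdot R \leq \frac{2n \, M \cdot \alpha}{-\kappa(Y)}.
\end{equation*}
As $M$ is big and Cartier, every curve through a general point satisfies $M \cdot R \geq 1$. This proves the upper bound. Taking $M$ ample, we see that general points of $X$ lie on rational curves of bounded degree, so that $X$ is uniruled.
\end{proof}

\section{Slopes of Frobenius pushforwards} \label{sect:variance}

In this section we bound $\Var(F^{e}_{*}\OO_{X})$ from above using covers and from below using Chern classes. Both bounds rely on the canonical filtration of the pullback of a pushforward, which was studied for the Frobenius morphism in \cite{Sun08} and \cite{KS08}.

For a bundle $\GG$ and a power $q$ of $p$, we let $T_{q}(\GG)$ denote the quotient of $\Sym \GG$ by the ideal generated by the $q$th powers of local sections of $\GG$. It is a graded bundle whose formation commutes with pullback. A local basis of $\GG$ yields a basis of $T_{q}(\GG)$ consisting of the monomials with all exponents less than $q$.

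\subsection{Upper bounds}

\begin{lemma} \label{lemm:filtration}
Let $\EE$ be a bundle with a filtration by subbundles and let $\EE'$ be the associated graded bundle. Then $\Var(\EE) \leq \Var(\EE')$.
\end{lemma}

\begin{proof}
Let $\lambda_{i}$ and $\lambda'_{i}$ be the strong slopes of $\EE$ and $\EE'$ and let $r$ be their common rank. Let $P(s)$ and $P'(s)$ be the sums of the first $s$ strong slopes, extended to concave piecewise linear functions on $[0,r]$. We have $P(r) = P'(r)$. If $s$ is a vertex of $P$ and $e \gg 0$, then $F^{e*}\EE$ has a subbundle of rank $s$ and degree $p^{e}P(s)$. Its associated graded is a subsheaf of $F^{e*}\EE'$ of the same rank and degree, so $P(s) \leq P'(s)$. By concavity of $P'$ we get $P \leq P'$ everywhere. Setting $\nu_{i} = \lambda_{i} + \lambda'_{i}$ and summing by parts,
\begin{equation*}
\|\EE'\|^{2} - \|\EE\|^{2} = \sum_{i=1}^{r-1} (P'(i) - P(i))(\nu_{i} - \nu_{i+1}) \geq 0.
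\end{equation*}
The claim follows since $\EE$ and $\EE'$ have the same slope.
\end{proof}

\begin{proposition} \label{prop:height1}
Let $g: Y' \to Y$ be a height $1$ morphism of covers and let $\EE$ be a bundle on $Y'$. Then
\begin{equation*}
\Var(g_{*}\EE) \leq \Var(\EE) + \frac{p^{2}-1}{12} \| \Omega_{Y'/Y} \|^{2}.
\end{equation*}
\end{proposition}

\begin{proof}
Set $\GG = \Omega_{Y'/Y}$. Over a big open subset both varieties are smooth, and $\OO_{Y'}$ is locally of the form $\OO_{Y}[z_{1},\ldots,z_{c}]/(z_{i}^{p} - b_{i})$ by \cite{KN82}. If $I$ is the ideal of the diagonal in $Y' \times_{Y} Y'$, it follows that $\bigoplus_{\ell} I^{\ell}/I^{\ell+1} \cong T_{p}(\GG)$. The powers of $I$ therefore induce a filtration of $g^{*}g_{*}\EE = \mathrm{pr}_{1*}\mathrm{pr}_{2}^{*}\EE$ with associated graded $\EE \otimes T_{p}(\GG)$. By Lemma \ref{lemm:filtration},
\begin{equation*}
\Var(g_{*}\EE) = \Var(g^{*}g_{*}\EE) \leq \Var(\EE) + \Var(T_{p}(\GG)).
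\end{equation*}

It remains to show that every bundle $\GG$ satisfies $\Var(T_{p}(\GG)) \leq \frac{p^{2}-1}{12}\|\GG\|^{2}$. Both sides are multiplied by $p^{2}$ under Frobenius pullback. Thus we may assume that the Harder--Narasimhan factors $\GG_{j}$ of $\GG$ are strongly semistable. Then $T_{p}(\GG)$ has a filtration with associated graded $\bigotimes_{j} T_{p}(\GG_{j})$. The degree $\ell$ part of $T_{p}(\GG_{j})$, when non-zero, is a quotient of $\GG_{j}^{\otimes \ell}$. By the splitting principle it has the same slope as $\GG_{j}^{\otimes \ell}$, so it is strongly semistable. Consequently, if $\lambda_{1},\ldots,\lambda_{c}$ are the strong slopes of $\GG$, then the strong slopes of $\bigotimes_{j} T_{p}(\GG_{j})$ are the numbers
\begin{equation*}
m_{1}\lambda_{1} + \ldots + m_{c}\lambda_{c}, \qquad 0 \leq m_{i} \leq p-1.
\end{equation*}
The uniform distribution on $\{0,\ldots,p-1\}$ has variance $\frac{p^{2}-1}{12}$, so these numbers have variance $\frac{p^{2}-1}{12} \sum \lambda_{i}^{2}$. We conclude by Lemma \ref{lemm:filtration}.
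\end{proof}

\subsection{Lower bounds}

\begin{proposition} \label{prop:lowerbound}
For every $e \geq 1$ we have
\begin{equation*}
\Var(F^{e}_{*}\OO_{X}) \geq \frac{1-p^{-2e}}{12} \br{K_{X}^{2} - 2c_{2}(X)} \br{D^{2}}.
\end{equation*}
\end{proposition}

\begin{proof}
For a vector bundle $\EE$ of rank $r$ defined on the whole smooth locus of $X$, set $\xi = c_{1}(\EE)/r$ and
\begin{equation*}
\delta(\EE) = \frac{\br{2\operatorname{ch}_{2}(\EE)}}{r} - \br{\xi^{2}}.
\end{equation*}
We first show that $\delta(\EE)\br{D^{2}} \leq \Var(\EE)$. Choose $h$ such that the Harder--Narasimhan factors $\GG_{j}$ of $F^{h*}\EE$ are strongly semistable. We regard them as torsion-free sheaves on the smooth locus. Set $r_{j} = \rk \GG_{j}$ and $\xi_{j} = c_{1}(\GG_{j})/(p^{h}r_{j})$, so that $\xi = \sum \frac{r_{j}}{r}\xi_{j}$. By the additivity of $\operatorname{ch}_{2}$ and Theorem \ref{theo:langer}.(3),
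\begin{equation*}
\delta(\EE) \leq \sum_{j} \frac{r_{j}}{r} \br{\xi_{j}^{2}} - \br{\xi^{2}} = \sum_{j} \frac{r_{j}}{r} \br{(\xi_{j} - \xi)^{2}}.
\end{equation*}
The Hodge index theorem on a general complete intersection surface gives
\begin{equation*}
\br{(\xi_{j} - \xi)^{2}}\br{D^{2}} \leq \br{(\xi_{j} - \xi) \cdot D}^{2}.
\end{equation*}
The numbers $\br{\xi_{j} \cdot D}$ are the strong slopes of $\EE$, so the claim follows.

Now let $q = p^{e}$ and $\EE = F^{e}_{*}\OO_{X}$. On the smooth locus, the powers of the ideal of the diagonal give a filtration of $F^{e*}\EE$ with associated graded $T_{q}(\Omega_{X})$. If $x_{1},\ldots,x_{n}$ are the Chern roots of $\Omega_{X}$, then the Chern roots of $T_{q}(\Omega_{X})$ are the sums $\sum m_{i}x_{i}$ with $0 \leq m_{i} \leq q-1$. Thus
\begin{equation*}
q^{2}\delta(\EE) = \delta(F^{e*}\EE) = \frac{q^{2}-1}{12} \Big\langle \sum_{i} x_{i}^{2} \Big\rangle = \frac{q^{2}-1}{12} \br{K_{X}^{2} - 2c_{2}(X)}. \qedhere
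\end{equation*}
\end{proof}

\subsection{Towers of covers}

Comparing the two bounds, we obtain a Chern class inequality from any tower of covers.

\begin{theorem} \label{theo:tower}
Let $Y_{m} \to \ldots \to Y_{1} \to Y_{0} = X$ be a tower in which $Y_{i+1} \to Y_{i}$ is the cover associated to a $p$-closed foliation on $Y_{i}$ with non-zero conormal bundle $\NN_{i}$. Then
\begin{equation*}
\br{K_{X}^{2} - 2c_{2}(X)} \br{D^{2}} \leq (1-p^{-2}) \sum_{i=0}^{m-1} \| \NN_{i} \|^{2} + \| \Omega_{Y_{m}} \|^{2}.
\end{equation*}
\end{theorem}

\begin{proof}
Set $Y = Y_{m}$. Choose $h$ such that $X^{1/p^{h}} \to X$ factors through $Y$, and write $X^{1/p^{h}} \to Y$ as a composition of morphisms of height $1$. Let $A$ be the sum of $\|\cdot\|^{2}$ over the relative cotangent bundles of these morphisms. For $e \geq 1$ we factor $X^{1/p^{h+e}} \to X$ as
\begin{equation*}
X^{1/p^{h+e}} \longrightarrow Y^{1/p^{e}} \to \ldots \to Y^{1/p} \to Y = Y_{m} \to \ldots \to Y_{0} = X.
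\end{equation*}
The first arrow is a copy of $X^{1/p^{h}} \to Y$ in which all strong slopes are divided by $p^{e}$. The relative cotangent bundle of $Y^{1/p^{j}} \to Y^{1/p^{j-1}}$ is $\Omega_{Y^{1/p^{j}}}$, which has norm $p^{-j}\|\Omega_{Y}\|$. By Lemma \ref{lemm:ekedahl} we have $\|\Omega_{Y_{i+1}/Y_{i}}\| = p^{-1}\|\NN_{i}\|$. Starting from the structure sheaf and applying Proposition \ref{prop:height1} to each height $1$ step, we find
\begin{equation*}
\Var(F^{h+e}_{*}\OO_{X}) \leq \frac{p^{2}-1}{12} \left( p^{-2e}A + \sum_{j=1}^{e} p^{-2j} \|\Omega_{Y}\|^{2} + p^{-2} \sum_{i=0}^{m-1} \|\NN_{i}\|^{2} \right).
\end{equation*}
We combine this with Proposition \ref{prop:lowerbound} and let $e$ go to infinity.
\end{proof}

\section{Covers with smaller canonical degree} \label{sect:covers}

Theorem \ref{theo:tower} is useful when the norms on its right hand side are controlled by degrees. This is the case for bundles whose strong slopes have essentially one sign: if $\EE$ has rank at most $n$, and its strong slopes are all $\geq -\eta$ or all $\leq \eta$ for some $\eta \geq 0$, then
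\begin{equation} \label{eq:onesign}
\|\EE\| \leq \sum_{i} |\lambda_{i}| \leq |\deg \EE| + 2n\eta.
\end{equation}

Our goal in this section is to build a tower in which every bundle is of this kind. We use two sources of foliations. The first is the positive part of the tangent bundle, as in \cite{Miyaoka87}. The second is the kernel of the second fundamental form of a subbundle that does not descend under Frobenius. The use of this kernel to produce a cover with smaller canonical degree is taken from the proof of \cite[Theorem 3.3]{JLR26}.

\begin{proposition} \label{prop:foliation}
Let $\epsilon > 0$, let $Y$ be a cover, and let $\lambda_{1} \geq \ldots \geq \lambda_{n}$ be the strong slopes of $\Omega_{Y}$. Suppose that $\lambda_{1} > n^{2}\epsilon$ and $\lambda_{n} < -n^{2}\epsilon$. Then $Y$ carries a $p$-closed foliation whose conormal bundle $\NN$ satisfies $\deg \NN \geq \epsilon$ and has all strong slopes $\geq -n\epsilon$.
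\end{proposition}

\begin{proof}
Let $k \geq 1$ be the smallest index with $\lambda_{k+1} < -k\epsilon$. It exists by the assumption on $\lambda_{n}$. For $i \leq k$ we have $\lambda_{i} \geq -(i-1)\epsilon$, and so
\begin{equation*}
\lambda_{k} \geq -n\epsilon, \qquad \lambda_{k+1} < 0, \qquad \lambda_{k} - \lambda_{k+1} > \epsilon.
\end{equation*}
For $e \gg 0$ the Harder--Narasimhan filtration provides an exact sequence of bundles
\begin{equation*}
0 \to \mathcal{A} \to F^{e*}\Omega_{Y} \to \mathcal{B} \to 0
\end{equation*}
in which $\mathcal{A}$ has strong slopes $p^{e}\lambda_{1},\ldots,p^{e}\lambda_{k}$ and $\mathcal{B}$ has strong slopes $p^{e}\lambda_{k+1},\ldots,p^{e}\lambda_{n}$. Choose $e \geq 0$ minimal such that a sequence with these strong slopes exists.

First suppose that $e = 0$. Let $\FF = \mathcal{B}^{\vee} \subset T_{Y}$. Its strong slopes are at least $-\lambda_{k+1}$, which is positive. So the strong slopes of $\FF \otimes \FF$ and of $F^{*}\FF$ are also at least $-\lambda_{k+1}$. Those of $T_{Y}/\FF = \mathcal{A}^{\vee}$ are at most $-\lambda_{k} < -\lambda_{k+1}$. By Lemma \ref{lemm:ekedahl}.(1), $\FF$ is a $p$-closed foliation. Its conormal bundle is $\mathcal{A}$, whose strong slopes are $\geq -n\epsilon$ and whose degree is at least $\lambda_{1} - (n-1)n\epsilon \geq \epsilon$.

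Next suppose that $e \geq 1$. Then $F^{e*}\Omega_{Y}$ carries the canonical connection $\nabla$ of a Frobenius pullback. If $\nabla$ preserved $\mathcal{A}$, then by Cartier descent \cite[Theorem 5.1]{Katz70} the sequence would be the Frobenius pullback of a sequence for $e-1$, contrary to the choice of $e$. Thus the $\OO_{Y}$-linear map
\begin{equation*}
T_{Y} \to \mathcal{A}^{\vee} \otimes \mathcal{B}, \qquad v \mapsto \big( \mathcal{A} \xrightarrow{\nabla_{v}} F^{e*}\Omega_{Y} \to \mathcal{B} \big)
\end{equation*}
is non-zero. Its kernel $\FF$ is the saturated subsheaf of vector fields $v$ for which $\nabla_{v}$ preserves $\mathcal{A}$. The curvature and the $p$-curvature of $\nabla$ vanish, so $\FF$ is a $p$-closed foliation. The quotient $T_{Y}/\FF$ is a non-zero subsheaf of $\mathcal{A}^{\vee} \otimes \mathcal{B}$, whose strong slopes are at most $-p^{e}(\lambda_{k} - \lambda_{k+1}) < -\epsilon$. Therefore $\NN = (T_{Y}/\FF)^{\vee}$ is non-zero and all of its strong slopes exceed $\epsilon$.
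\end{proof}

\begin{corollary} \label{coro:goodtower}
For every $\epsilon > 0$ there is a tower $Y_{m} \to \ldots \to Y_{0} = X$ as in Theorem \ref{theo:tower} such that
\begin{equation*}
\deg \NN_{i} \geq \epsilon, \qquad \|\NN_{i}\| \leq \deg \NN_{i} + 2n^{2}\epsilon, \qquad \|\Omega_{Y_{m}}\| \leq |\kappa(Y_{m})| + 2n^{3}\epsilon.
\end{equation*}
\end{corollary}

\begin{proof}
As long as $Y_{i}$ satisfies the hypothesis of Proposition \ref{prop:foliation}, we let $Y_{i+1}$ be the cover associated to the resulting foliation. By Lemma \ref{lemm:ekedahl}.(2) each step lowers $\kappa$ by at least $\epsilon/2$. By Lemma \ref{lemm:bendandbreak} the numbers $\kappa(Y_{i})$ are bounded below, so the process stops at some $Y_{m}$. The strong slopes of $\Omega_{Y_{m}}$ are then all $\leq n^{2}\epsilon$ or all $\geq -n^{2}\epsilon$. The bounds on the norms follow from \eqref{eq:onesign}.
\end{proof}

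\section{Chern class inequalities} \label{sect:inequalities}

We can now prove the inequalities stated in the introduction.

\begin{proof}[Proof of Theorem \ref{theo:general}]
Set $\kappa = \kappa(X) = K_{X} \cdot \alpha$. Fix $0 < \epsilon < 1$ and take the tower of Corollary \ref{coro:goodtower}. Write $u_{i} = \deg \NN_{i}$, $u = \sum u_{i}$ and $\kappa' = \kappa(Y_{m})$. By Lemma \ref{lemm:ekedahl}.(2) and the definition of $\tau$,
\begin{equation*}
u = \frac{p}{p-1}(\kappa - \kappa'), \qquad -\tau \leq \kappa' \leq \kappa.
\end{equation*}
In particular $u$ and $\kappa'$ are bounded independently of $\epsilon$. Since each $u_{i} \geq \epsilon$ we have $m\epsilon \leq u$, so that
\begin{equation*}
\sum_{i} \|\NN_{i}\|^{2} \leq \sum_{i} (u_{i} + 2n^{2}\epsilon)^{2} \leq u^{2} + (4n^{2} + 4n^{4})\epsilon u.
\end{equation*}
Theorem \ref{theo:tower} now gives
\begin{equation*}
\br{K_{X}^{2} - 2c_{2}(X)}\br{D^{2}} \leq (1-p^{-2})u^{2} + \kappa'^{2} + O(\epsilon) = \frac{p+1}{p-1}(\kappa - \kappa')^{2} + \kappa'^{2} + O(\epsilon).
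\end{equation*}
The function $\phi(t) = \frac{p+1}{p-1}(\kappa - t)^{2} + t^{2}$ is convex, so $\phi(\kappa') \leq \max\{\phi(-\tau),\phi(\kappa)\}$. We have $\phi(\kappa) = \kappa^{2}$. This is at most $(\kappa + \tau)^{2}$ if $\kappa \geq 0$ and at most $\tau^{2}$ if $\kappa < 0$. In either case $\phi(\kappa') \leq \phi(-\tau)$, and the theorem follows by letting $\epsilon$ go to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By continuity we may assume that the $H_{i}$ are ample $\QQ$-divisors. Let $A$ be an ample divisor and set $D = K_{X} + tA$ for a rational number $t > 0$. Then $0 \leq \br{K_{X} \cdot D} \leq \br{D^{2}}$. By Lemma \ref{lemm:bendandbreak} we have $\tau = 0$, so Theorem \ref{theo:general} yields
\begin{equation*}
\br{K_{X}^{2} - 2c_{2}(X)} \leq \frac{p+1}{p-1} \cdot \frac{\br{K_{X} \cdot D}^{2}}{\br{D^{2}}} \leq \frac{p+1}{p-1}\br{K_{X} \cdot D}.
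\end{equation*}
Letting $t$ go to $0$, we obtain $\br{c_{2}(X)} \geq -\frac{1}{p-1}\br{K_{X}^{2}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:notbig}]
In the first case $K_{X}^{2} \cdot H_{1} \cdots H_{n-2} = 0$ for all nef $H_{i}$. In the second case $K_{X}^{n} = 0$ and we take every $H_{i}$ to be $K_{X}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:uniruled}]
Again we may assume that the $H_{i}$ are ample. Let $L = \pm K_{X}$ be nef and big and set $D = L + tA$ as above. Applying Lemma \ref{lemm:bendandbreak} to $M = aL$ gives $\tau \leq 2na\br{L \cdot D}$. Since $\frac{p+1}{p-1} \leq 3$ and $0 \leq \br{L \cdot D} \leq \br{D^{2}}$, Theorem \ref{theo:general} shows that
\begin{equation*}
\br{K_{X}^{2} - 2c_{2}(X)} \leq \big( 3(1+2na)^{2} + 4n^{2}a^{2} \big) \br{L \cdot D}.
\end{equation*}
The constant equals $1 + 2(2na+1)(4na+1)$, and $\br{L \cdot D}$ tends to $\br{K_{X}^{2}}$ as $t$ goes to $0$.
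\end{proof}

\section{Examples} \label{sect:examples}

For the inequalities in the proof of Theorem \ref{theo:main} to be nearly equalities, the tower should consist of a single step with a conormal bundle of rank $1$, and this step should remove almost all of the canonical degree. We therefore start from a fixed non-uniruled variety and divide it by very negative foliations of rank $1$ with isolated singularities. Our foliations are lifts to Fermat hypersurfaces of the vector fields $\sum y_{i}^{q} \partial/\partial y_{i}$ on projective space. For $q = p$ this vector field was used in \cite{Hirokado99} to construct a non-liftable Calabi--Yau threefold.

Throughout this section we fix $n \geq 3$. For $d$ prime to $p$, we let $V_{d} \subset \PP^{n+1}$ be the smooth hypersurface defined by $f = x_{0}^{d} + \ldots + x_{n+1}^{d}$.

\subsection{Non-uniruled Fermat hypersurfaces}

\begin{lemma} \label{lemm:fermat}
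Set $d_{0} = 1 + p + \ldots + p^{n+1}$. If $d$ is a multiple of $d_{0}$ that is prime to $p$, then $V_{d}$ is not uniruled.
\end{lemma}

\begin{proof}
There is a finite surjection $V_{d} \to V_{d_{0}}$, so we may assume that $d = d_{0}$. Write $V = V_{d}$. The group $H^{n}(V,\OO_{V}) \cong H^{n+1}(\PP^{n+1},\OO(-d))$ has a basis of monomials $x^{-a}$ with all $a_{i} \geq 1$ and $\sum a_{i} = d$. Frobenius sends $x^{-a}$ to $f^{p-1}x^{-pa}$, where monomials with a non-negative exponent are set to zero.

Suppose that $a$ is a permutation of $(1,p,\ldots,p^{n+1})$, and let $j$ be the index with $a_{j} = p^{n+1}$. For $i \neq j$ we have $pa_{i} < d$. Thus the only term of $f^{p-1}$ which contributes is $x_{j}^{(p-1)d}$. Since $p^{n+2} - (p-1)d = 1$, the image of $x^{-a}$ is $x^{-a'}$ for another permutation $a'$ of $(1,p,\ldots,p^{n+1})$. So Frobenius is not nilpotent on $H^{n}(V,\OO_{V})$.

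By the Artin--Schreier sequence, $H^{i}_{et}(V,\ZZ/p)$ is non-zero for $i = n$ and zero for $i = n \pm 1$. Hence $H^{n}_{et}(V,\ZZ_{p})$ is non-zero and torsion-free. This group is the Frobenius-fixed part of $H^{n}(V,W\OO_{V})$, so $H^{n}(V,W\OO_{V}) \otimes \QQ \neq 0$. For a smooth projective uniruled $n$-fold this group vanishes by \cite{PZ21}.
\end{proof}

\subsection{Inseparable quotients}

\begin{construction} \label{cons:quotient}
Let $r > 1$ be a power of $p$. Fix a multiple $d$ of $d_{0}$ with $d \equiv 1 \pmod{r}$, set $V = V_{d}$, and let $H$ be the hyperplane class. For a power $q \geq r$ of $p$, set $s = d(q-1)$. Note that $r$ divides both $d-1$ and $s+1$.

On the chart $x_{j} \neq 0$ of $\PP^{n+1}$, set $t_{i} = x_{i}/x_{j}$ and $w_{i} = t_{i} - t_{i}^{s+1}$ for $i \neq j$. The $w_{i}$ are \'etale coordinates. The formula
\begin{equation*}
\zeta \cdot t_{i} = t_{i}^{s+1} + \zeta w_{i}
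\end{equation*}
defines an action of the group scheme $\mu_{r}$ on this chart, for which all $r$th powers have weight $0$ and the $w_{i}$ have weight $1$. The dehomogenized equation of $V$ decomposes as
\begin{equation*}
f = \Big( 1 + \sum_{i} t_{i}^{d+s} \Big) + \sum_{i} t_{i}^{d-1}w_{i}.
\end{equation*}
Since $d + s = dq$, its components of weight $0$ and $1$ are $f^{q}$ and $f - f^{q}$. Both lie in the ideal $(f)$, so the action preserves $V$.

On every chart the action is obtained from the substitution $x_{i} \mapsto x_{i} + \theta x_{i}^{s+1}$, where $\theta^{r} = 0$, by setting $\zeta = (1 + \theta x_{j}^{s})^{-1}$. Therefore the invariant functions agree on overlaps, and the quotients of the charts glue to a finite purely inseparable morphism
\begin{equation*}
h: V \to Z
\end{equation*}
onto a normal variety. The relative $r$-power Frobenius of $V$ factors through $h$. Thus $Z$ is projective, there is an ample $\QQ$-divisor $H_{Z}$ with $h^{*}H_{Z} \sim_{\QQ} H$, and $Z$ is not uniruled by Lemma \ref{lemm:fermat}.

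Let $\Sigma \subset V$ be the fixed scheme, which is defined on each chart by the $w_{i}$. It is finite and reduced, and it is cut out by the forms $x_{i}x_{j}^{s+1} - x_{j}x_{i}^{s+1}$ of degree $s+2$.
\end{construction}

\begin{lemma} \label{lemm:chern}
The variety $Z$ is smooth away from $h(\Sigma)$, the divisor $K_{Z}$ is $\QQ$-Cartier and ample, and
\begin{equation*}
\lim_{q \to \infty} \frac{c_{2}(Z) \cdot H_{Z}^{n-2}}{K_{Z}^{2} \cdot H_{Z}^{n-2}} = -\frac{1}{r-1}.
\end{equation*}
\end{lemma}

\begin{proof}
Near a point of $V \setminus \Sigma$ some $w = w_{i}$ is a unit of weight $1$. There we have $\OO_{V} = \OO_{Z}[w]/(w^{r} - b)$ for a function $b$ on $Z$. So $h$ is flat at this point and $Z$ is smooth at its image.

On $V \setminus \Sigma$ the sheaf $\Omega_{V/Z}$ is the line bundle generated by $dw$. Its dual is the subbundle of $T_{V}$ spanned by the generator $\sum w_{i} \partial/\partial t_{i}$ of the action. This generator is $-x_{j}^{-s}\sum x_{i}^{s+1}\partial/\partial x_{i}$, so $\Omega_{V/Z} \cong \OO(s)$. The kernel of $h^{*}\Omega_{Z} \to \Omega_{V}$ is the line bundle generated by $db$, and the map $(d\varphi)^{\otimes r} \mapsto d(\varphi^{r})$ identifies $\Omega_{V/Z}^{\otimes r}$ with this kernel. We obtain an exact sequence of vector bundles on $V \setminus \Sigma$
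\begin{equation*}
0 \to \OO(rs) \to h^{*}\Omega_{Z} \to \Omega_{V} \to \OO(s) \to 0.
\end{equation*}
It follows that
\begin{align*}
h^{*}K_{Z} & = \big( d - n - 2 + (r-1)s \big) H, \\
h^{*}\big( K_{Z}^{2} - 2c_{2}(Z) \big) & = \big( n + 2 - d^{2} + (r^{2}-1)s^{2} \big) H^{2}.
\end{align*}
The first formula shows that $K_{Z}$ is $\QQ$-linearly equivalent to a positive multiple of $H_{Z}$. As $n \geq 3$, the finite set $\Sigma$ does not affect the intersection numbers. When $q$ grows, $d$ stays fixed and $s$ goes to infinity. So the ratio in the statement tends to
\begin{equation*}
\frac{(r-1)^{2} - (r^{2}-1)}{2(r-1)^{2}} = -\frac{1}{r-1}. \qedhere
\end{equation*}
\end{proof}

\begin{lemma} \label{lemm:resolution}
If $r < n$ then $Z$ is terminal. If $r \geq n$ and $q$ is large, then $Z$ has a projective resolution $\widetilde{Z} \to Z$, which is an isomorphism away from $h(\Sigma)$, such that $K_{\widetilde{Z}}$ is nef and big. If moreover $r > n$ then $K_{\widetilde{Z}}$ is ample.
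\end{lemma}

\begin{proof}
Let $\widetilde{V} \to V$ be the blow-up of $\Sigma$ and let $E$ be its exceptional divisor. At a point of $\Sigma$, some $n$ of the $w_{i}$ form a system of local parameters $\xi_{1},\ldots,\xi_{n}$ of weight $1$ on $V$. On a chart of the blow-up, $\xi_{1}$ has weight $1$ and the $\xi_{i}/\xi_{1}$ have weight $0$. The quotient $\widetilde{h}: \widetilde{V} \to \widetilde{Z}$ is thus smooth, with coordinates $\xi_{1}^{r}$ and $\xi_{i}/\xi_{1}$. So $\widetilde{Z} \to Z$ is a resolution, and its reduced exceptional divisor $E'$ satisfies $\widetilde{h}^{*}E' = rE$.

Formally locally this is the blow-up of the vertex of the cone over the $r$th Veronese embedding of $\PP^{n-1}$. Hence every component of $E'$ has discrepancy $\frac{n-r}{r}$. This proves the statements for $r < n$ and for $r = n$. If $r > n$, then
\begin{equation*}
\widetilde{h}^{*}K_{\widetilde{Z}} = \big( d - n - 2 + (r-1)s \big) H - (r-n)E = (r-n)\big( (s+2)H - E \big) + cH
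\end{equation*}
where $c = d - n - 2 + (n-1)s - 2(r-n)$ is positive for large $q$. Since $\Sigma$ is cut out by forms of degree $s+2$, the divisors $H$ and $(s+2)H - E$ together embed $\widetilde{V}$ in a product of projective spaces. So any positive combination of them is ample. As $\widetilde{h}$ is finite, $K_{\widetilde{Z}}$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:examples}]
The intersection numbers in Lemma \ref{lemm:chern} can be computed on a surface that avoids $h(\Sigma)$. Thus they are unchanged if we replace $Z$ by $\widetilde{Z}$ and $H_{Z}$ by its pullback. This pullback is nef, so any strict inequality between these numbers persists for nearby ample classes on $\widetilde{Z}$.

For (1), we choose $r > n$ and $q$ large and take $X = \widetilde{Z}$. For (2), we choose $r = p$ and $q$ large, and take $X = Z$ if $p < n$ and $X = \widetilde{Z}$ if $p \geq n$. In each case $X$ is not uniruled by Construction \ref{cons:quotient}, and the remaining properties follow from Lemmas \ref{lemm:chern} and \ref{lemm:resolution}.
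\end{proof}

\end{document}
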